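\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\nr}[1]{\Vert #1\Vert}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1.}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Measurable absorption in generic media]{Geometric control with measurable absorption in generic two-dimensional media}
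\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider waves in dimension two, damped by an arbitrary nonnegative bounded measurable function. We prove resolvent estimates without loss whenever the almost everywhere geometric control condition is stable under smooth perturbations of the medium. As a consequence, for every such damping on a closed surface, the conjecture of Burq and G\'erard on uniform stabilization is true for all metrics outside a meagre set. We also obtain a necessary and sufficient condition for the dissipative Helmholtz equation in the plane with a generic refraction index.
\end{abstract}

\maketitle

\section{Introduction}

A high frequency wave in an absorbing medium is described by the Helmholtz equation
\begin{equation}\label{helm}
(H_h-E)u=S,\qquad H_h=-h^2\Delta+V_1(x)-ihV_2(x).
\end{equation}
The small parameter $h$ measures the wave length, $E-V_1>0$ is the square of the refraction index, and $V_2\geq0$ is the absorption. For smooth coefficients, J.~Royer \cite{Roy10} showed that the resolvent is of size $O(h^{-1})$ in weighted spaces exactly when each bounded classical trajectory meets $\{V_2>0\}$. The analogous problem on a closed Riemannian manifold $(M,g)$ concerns the damped wave equation
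\begin{equation}\label{wave}
\partial_t^2u-\Delta_gu+a(x)\partial_tu=0,\qquad a\geq0.
\end{equation}
One says that it is \emph{uniformly stabilized} if the energy $\mathcal E=\nr{\nabla u}^2+\nr{\partial_tu}^2$ of all solutions satisfies $\mathcal E(t)\leq Ce^{-t/C}\mathcal E(0)$. For continuous $a$ this holds exactly when each geodesic meets $\{a>0\}$ (see \cite{RT74,BLR92}).

Both equations make sense as soon as the absorption is bounded and measurable. The natural condition is then that, for some $T,c>0$,
\begin{equation}\label{G}
\int_0^Ta(\gamma_w(t))\,dt\geq c\quad\text{for almost every }w\in S^*M,
\end{equation}
where $\gamma_w$ is the geodesic issued from $w$. N.~Burq and P.~G\'erard \cite{BG20} introduced this condition in an equivalent form. They proved that it is necessary for uniform stabilization and conjectured that it is sufficient. Sufficiency is known on flat two-dimensional tori for combinations of characteristic functions of polygons \cite{BG20} (see \cite{Rou24} for polyhedra) and, by a recent result of B.~Jaye and R.~Sethi \cite{JS26}, under a Sobolev regularity assumption. For general measurable sets, \cite{GJM22} gives estimates from a neighborhood of the set. The difficulty is that a measurable damping can sit in the dark fringes of an interference pattern, at any scale between $h$ and $h^{1/2}$, and semiclassical measures do not see these fringes.

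In this paper we make no regularity or structure assumption on the absorption, and we allow no loss in the estimates. We prove the following.
\begin{itemize}
\item On a closed surface, if \eqref{G} holds with the same constants for all metrics conformal to $g$ and $C^\infty$-close to $g$, then \eqref{wave} is uniformly stabilized (theorem \ref{th-stable}).
\item For every closed surface and \emph{every} nonnegative $a\in L^\infty$, the Burq--G\'erard conjecture is true for all smooth metrics outside a meagre set (theorem \ref{th-generic}).
\item For every nonnegative compactly supported $V_2\in L^\infty(\R^2)$ and generic $V_1<E$, the $O(h^{-1})$ estimate for \eqref{helm} is equivalent to the analogue of \eqref{G} (theorem \ref{th-helm}).
\end{itemize}
We do not settle the conjecture for the exceptional metrics, nor in higher dimension.

In section \ref{sec-model} we study a dispersive equation on the line. We show that a solution which is small on a measurable set is also small on a regularization of this set, at a scale larger than the wave length by a power. The proof uses the $L^4$ orthogonality of \cite{Fef73,Cor77,Zyg74} (see \cite{Naz94,BZ19} for its role in control from measurable sets), a Whitney decomposition as in \cite{TVV98}, and a truncation of wave packets in the spirit of \cite{GMW24}. These are combined with an induction on scales in which the constant does not grow, and with Jensen's inequality along rays.

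In section \ref{sec-quasi} we iterate this result and reach the scale $h^\kappa$, for any $\kappa>\frac12$, for quasimodes with variable coefficients. An escape function, as in \cite{GM88,Roy10}, then controls them along rays of length $h^\alpha$, for any small $\alpha>0$. In section \ref{sec-surface} we deduce that an undamped quasimode produces a chain of short, almost undamped arcs. Since $\alpha$ is arbitrarily small, these arcs can be joined into a geodesic of a $C^\infty$-close metric, which contradicts stability. Finally, we return to \eqref{helm} in section \ref{sec-helm}.

\section{Rough weights for a family of dispersive equations}\label{sec-model}

\subsection{Waves and local densities}
We fix constants $c_0>0$ and $C_3,C_4,\dots$ For $N\geq1$, let $\mathcal D_N$ be the set of $\Phi\in C^\infty(\R,\R)$ such that
\[
\Phi(0)=\Phi'(0)=0,\qquad c_0\leq\Phi''\leq c_0^{-1},\qquad|\Phi^{(j)}|\leq C_jN^{2-j}\quad(j\geq3).
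\]
We consider $u(t)=e^{-it\Phi(D)}f$, with $\Phi\in\mathcal D_N$ and $f\in L^2(\R)$. We call $u$ an \emph{$N$-wave} if $\supp\hat f\subset[-N,N]$. Multiplication by a plane wave and the change of variables $(t,x)\mapsto(r^2t,r(x-t\Phi'(\xi_0)))$ replace $\Phi$ by
\begin{equation}\label{galileo}
r^{-2}\big(\Phi(\xi_0+r\xi)-\Phi(\xi_0)-r\xi\Phi'(\xi_0)\big).
\end{equation}

In this section convolutions act on $x$ only, and $\lesssim$, $\asymp$ hide constants which depend only on $c_0$, the $C_j$ and fixed cutoff functions. A \emph{weight} is a measurable function $a:\R^2\to[0,1]$ which vanishes for $t\notin[0,1]$. We fix an even probability density $\varphi\in C_0^\infty(]-1,1[)$ and write $\varphi_k(x)=k\varphi(kx)$. Our goal is:

\begin{theorem}\label{th-model}
For each $\delta>0$ there exist $C,N_0$ such that, for all $N\geq N_0$, all $N$-waves $u$ and all weights $a$,
\[
\iint(a*\varphi_{N^{19/20}})|u|^2\leq C\iint a|u|^2+\delta\nr f^2.
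\]
\end{theorem}

Let $p_k(x)=k/(\pi(1+k^2x^2))$, so that $p_k*p_l\leq2p_l$ for $l\leq k$. Let $0\leq\chi\in C_0^\infty(]-1,1[)$ satisfy $\sum_{n\in\Z}\chi(\xi-n)=1$, and let $\tilde\chi\in C_0^\infty(]-2,2[)$ be equal to $1$ on $[-\frac32,\frac32]$. For an $N$-wave $u$, $1\leq k\leq N$ and $\tau\subset\Z$ we set
\begin{gather*}
\rho=|u|^2,\qquad\rho_k=\rho*p_k,\qquad u_n=\chi(D/k-n)u,\qquad S_n=|u_n|^2*p_k,\\
u_\tau=\sum_{n\in\tau}u_n,\qquad S_\tau=\sum_{n\in\tau}S_n.
\end{gather*}

\begin{lemma}\label{lem-basic}
\begin{enumerate}[(i)]
\item $|u_\tau|^2*p_k\lesssim S_\tau$ and $S_\Z\asymp\rho_k$.
\item $|u_n|^2\lesssim S_n$ and $S_n(t+s,x+s\Phi'(nk)+y)\lesssim\jp{k^2s}^4\jp{ky}^2S_n(t,x)$.
\item If $Nk|s|+k|y|\lesssim1$ then $\rho_k(t+s,x+y)\asymp\rho_k(t,x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\sigma(x)=\sin x/x$ we have $p_1(x)\asymp\sigma(x)^2+\sigma(x+1)^2$. The spectra of the functions $\sigma(k\cdot-y)u_n$ have bounded overlap, whence the first inequality. Next, $u_n(x)=\int k\check\chi(ky)e^{inky}u(x-y)\,dy$, so Bessel's inequality on intervals of length $2\pi/k$ gives $\sum|u_n|^2\lesssim\rho_k$. This proves (i). After two integrations by parts, the kernel $K_s$ of $\tilde\chi(D/k-n)e^{-is\Phi(D)}$ satisfies
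\begin{equation}\label{kernel}
|K_s(s\Phi'(nk)+y)|\lesssim\jp{k^2s}^2p_k(y).
\end{equation}
This gives (ii). Finally (iii) follows from (i) and (ii), since $|\Phi'(nk)|\lesssim N$ when $u_n\neq0$.
\end{proof}

\subsection{Uniform integrability}

\begin{lemma}\label{lem-level}
Let $u$ be an $N$-wave, $\alpha>0$, and let $E\subset\{\rho_k\leq\alpha\}$ have finite measure. Then
\[
\iint_E\rho\lesssim\alpha|E|+\Big(\alpha|E|\iint_{E^*}\rho_k\Big)^{1/2},
\]
where $E^*=E+\{|s|<Ck^{-2},\ |y|<CNk^{-2}\}$ for a fixed constant $C$.
\end{lemma}

\begin{proof}
\step1 For $j\geq3$ consider the dyadic intervals of $2^j$ integers. Write $\tau\sim\tau'$ if $\tau,\tau'$ have the same length and are not adjacent, but have adjacent parents. The sets $\tau\times\tau'$ are disjoint and cover all pairs with $|n-n'|\geq16$. Hence
\[
\rho=\sum_{\tau\sim\tau'}u_\tau\overline{u_{\tau'}}+O(\rho_k).
\]
Fix a pair for which $F=u_\tau\overline{u_{\tau'}}\neq0$. Let $d=2^jk$, let $v=\Phi'(n_0k)$ for some $n_0\in\tau$, and let $\tau^*\supset\tau'$ be the interval concentric with $\tau$ and nine times longer. Note that $|v|\lesssim N$. Set
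\[
|(s,y)|_R=\max(kd|s|,k|y-vs|),\qquad R=\{|\cdot|_R<1\}.
\]
By lemma \ref{lem-basic},
\begin{equation}\label{slow}
S_n(z+z')\lesssim(1+|z'|_R)^6S_n(z),\qquad n\in\tau^*,\quad z,z'\in\R^2.
\end{equation}

\step2 Let $R'$ be a translate of $R$. Take a Schwartz function $\psi$ adapted to $R'$, with $|\psi|\geq1$ on $R'$ and space-time spectrum in $\{(\omega,\eta):|\eta|\leq k,\ |\omega+v\eta|\leq kd\}$. The spectra of $\psi u_\tau$ and $\psi u_{\tau'}$ lie in $\{|\omega+\Phi(\xi)|\lesssim kd\}$, above two intervals on which the values of $\Phi'$ differ by $\gtrsim d$. So one of them meets any translate of the other in a set of area $\lesssim k^2d\asymp|R|^{-1}$. Plancherel's theorem, the Cauchy--Schwarz inequality, lemma \ref{lem-basic}(i) and \eqref{slow} give
\begin{equation}\label{bilin}
\iint_{R'}|F|^2\lesssim|R|^{-1}\nr{\psi u_\tau}^2_{L^2(\R^2)}\nr{\psi u_{\tau'}}^2_{L^2(\R^2)}\lesssim\iint_{R'}S_\tau S_{\tau'}.
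\end{equation}

\step3 The spectrum of $F$ lies in $\{d/2\leq|\eta|\leq5d,\ |\omega+v\eta|\lesssim d^2\}$. These sets, slightly enlarged, have bounded overlap when the pair varies. Thus $F(z)=\int K(z')F(z+z')\,dz'$, where $K=K_{\tau,\tau'}$ is an $L^1$-normalized Schwartz kernel adapted to $2^{-j}R$, and the functions $b_{\tau,\tau'}(z)=\int_EK(z-z')\,dz'$ satisfy $\sum\nr{b_{\tau,\tau'}}_{L^2}^2\lesssim|E|$. We have
\[
\Big|\iint_EF\Big|\leq\nr{b_{\tau,\tau'}}_{L^2}\nr F_{L^2(E+R)}+\int_E\int_{z'\notin R}|K(z')||F(z+z')|\,dz'\,dz.
\]
Since $|F|\lesssim2^jS_{\tau^*}$, the last term is $\lesssim2^{-j}\iint_ES_{\tau^*}$, by \eqref{slow} and the decay of $K$. Its sum over all pairs is $\lesssim\alpha|E|$.

Tile the plane by translates of $R$. The tiles which meet $E+R$ lie in $E^*$, and $S_{\tau^*}\leq C\alpha$ on them. So by \eqref{bilin},
\[
\sum_{\tau\sim\tau'}\nr F_{L^2(E+R)}^2\lesssim\iint_{E^*}\sum_{\tau\sim\tau'}\one_{\{S_{\tau^*}\leq C\alpha\}}S_\tau S_{\tau'}\lesssim\alpha\iint_{E^*}\rho_k.
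\]
For the last inequality fix a point and an integer $n$. The intervals $\tau'$ which occur with some $\tau\ni n$ are disjoint, and they all lie in the largest of the corresponding $\tau^*$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{prop-ui}
There is a function $\omega$, with $\omega(K)\to0$ as $K\to\infty$, such that for all $N\geq1$ and all $N$-waves,
\[
\int_0^1\!\!\int\rho\,\one_{\{\rho>K\rho_{N^{0.81}}\}}\,dx\,dt\leq\omega(K)\nr f^2.
\]
\end{proposition}

\begin{proof}
\step1 Let $\nr f=1$ and $\theta=9/10$. Unless otherwise stated, integrals are over $[0,1]\times\R$. We claim that for some $A\geq1$ and all $\lambda\geq1$,
\begin{equation}\label{ind}
\iint(\rho-\lambda\rho_{N^\theta})_+\leq A\lambda^{-1/3}.
\end{equation}
Implicit constants below do not depend on $A$. Suppose \eqref{ind} is known for $k$-waves, with $k\leq N$. By \eqref{galileo} it applies to each $u_n$. Convolving with $p_k$, summing over $n$ and using lemma \ref{lem-basic}(i), we get
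\begin{equation}\label{mix}
\iint(\rho_k-C\lambda\rho_{k^\theta})_+\lesssim A\lambda^{-1/3}.
\end{equation}

\step2 It is enough to prove \eqref{ind} for $\lambda\geq\lambda_0$, with $\lambda_0$ independent of $A$, since we can then take $A=\lambda_0$. For $N\leq2$ this is clear, because $\rho\lesssim\rho_{N^\theta}$. By induction we may assume that \eqref{ind} holds for all parameters up to $k=N^\theta$. Let $l=N^{\theta^3}$. We use \eqref{mix} with $(k,\lambda^3)$ and with $(k^\theta,\lambda^{12})$ to obtain
\[
\iint(\rho_k-C^2\lambda^{15}\rho_l)_+\lesssim A/\lambda.
\]
Let $B=\{\rho_k>C_1\lambda^{15}\rho_l\}\cup\{\rho_k<\rho_l/\lambda\}$, and let $\tilde B$ be its $k^{-1}$-neighborhood in the $x$ variable. We have $\one_B\lesssim\one_{\tilde B}*p_k$, and $\rho_k/\rho_l$ varies by a bounded factor over a distance $k^{-1}$. So for a large constant $C_1$,
\begin{equation}\label{outside}
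\iint_B\rho\lesssim\iint_{\tilde B}\rho_k\lesssim A/\lambda.
\end{equation}

\step3 For $\alpha\in2^\Z$ let
\[
E_\alpha=\{0\leq t\leq1,\ \alpha/2<\rho_k\leq\alpha,\ \rho>\lambda\rho_k\}\setminus B.
\]
Then $\alpha|E_\alpha|\leq2\lambda^{-1}\iint_{E_\alpha}\rho$. For large $\lambda$, lemma \ref{lem-level} therefore gives
\[
\iint_{E_\alpha}\rho\lesssim\lambda^{-1}\iint_{E_\alpha^*}\rho_k.
\]
Since $Nl\leq k^2$, lemma \ref{lem-basic}(iii) at scale $l$ shows that $\lambda^{-15}\lesssim\rho_l/\alpha\lesssim\lambda$ on $E_\alpha^*$. Hence the sets $E^*_\alpha$, which lie in a bounded time interval, overlap at most $O(\log\lambda)$ times. With \eqref{outside}, the left side of \eqref{ind} is $\lesssim(A+\log\lambda)/\lambda$. This is at most $A\lambda^{-1/3}$ for $\lambda\geq\lambda_0$, which closes the induction.

Finally, \eqref{ind} and \eqref{mix} with $(N^\theta,\lambda^4)$ give $\iint(\rho-C\lambda^5\rho_{N^{0.81}})_+\lesssim A\lambda^{-1/3}$, and the proposition follows.
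\end{proof}

\subsection{Frequency cutoffs}
The next lemma is of Logvinenko--Sereda type \cite{LS74}. Convexity of $\Phi$ makes the constant independent of the ratio $N/r$.

\begin{lemma}\label{lem-jensen}
Let $\mathcal B$ be a bounded subset of $C_0^\infty(\R)$ and $\delta>0$. There exists $C$ such that for all $N\geq1$, $\Phi\in\mathcal D_N$, $f\in L^2$, $\beta\in\mathcal B$, $\xi_0\in\R$, $1\leq r\leq8N$ and all weights $a$,
\[
\iint a\Big|\beta\Big(\frac{D-\xi_0}r\Big)u\Big|^2\leq C\iint a|u|^2+\delta\nr f^2.
\]
\end{lemma}

\begin{proof}
We may assume $\hat f\in C_0^\infty$. By \eqref{galileo} we reduce to the multiplier $\beta(D)$ on the time interval $[0,r^2]$, with allowed error $\delta r^2\nr f^2$. Cover this strip by unit squares $Q$ with lower left corners $(t_Q,x_Q)\in\Z^2$, and put
\[
M_Q=\iint_{\R^2}|u|^2\jp{t-t_Q}^{-2}\jp{x-x_Q}^{-2}.
\]
Then $\sum M_Q\lesssim r^2\nr f^2$. It suffices to prove, for each $\eta>0$,
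\begin{equation}\label{square}
\iint_Qa|\beta(D)u|^2\leq C_\eta\iint_Qa|u|^2+C\eta M_Q.
\end{equation}
Take $Q=[0,1]^2$ and $M_Q=1$.

As $\Phi\geq0$, the function $t\mapsto u(t,x)$ is bounded and holomorphic in the lower half-plane. Let $t\in[0,1]$. Poisson's formula gives $\nr{\jp x^{-1}u(t-i/2)}\lesssim1$. The kernel of $e^{-\Phi(D)/2}$ is holomorphic and $O(\jp z^{-2})$ in $|\im z|<1$. Hence $v_t=u(t-i)$ is holomorphic and $O(\jp z)$ in this strip. Moreover $\beta(D)u(t)$ is the convolution of $v_t$ with the kernel of $(\beta e^\Phi)(D)$, which is $O(\jp x^{-3})$. In particular $|\beta(D)u|\leq C$ on $Q$.

Let $\e\in]0,1[$. If $\{|u|\leq\e\}\cap Q$ has measure at most $\eta$, then $\iint_Qa\leq\eta+\e^{-2}\iint_Qa|u|^2$ and \eqref{square} follows. Otherwise there is a set of $x\in[0,1]$, of measure at least $\eta/4$, for which $|u(s,x)|\leq\e$ on a set of $s\in[0,1]$ of measure $\geq\eta/2$, and $\int|u(s,x)|^2\jp s^{-2}ds\leq8/\eta$. For these $x$, subharmonicity gives
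\[
\log|v_t(x)|\leq\frac1\pi\int\frac{\log|u(s,x)|}{1+(s-t)^2}\,ds\leq\frac\eta{4\pi}\log\e+C_\eta.
\]
By Montel's theorem and the isolated zeros principle, $v_t$ is then as small as we like on any given compact interval, provided $\e$ is small enough. So we can choose $\e$, depending on $\eta$ and $\mathcal B$, such that $|\beta(D)u|^2\leq\eta$ on $Q$. Again \eqref{square} holds.
\end{proof}

\subsection{Regularization of the weight}
We first treat data whose frequency pieces are not concentrated in space.

\begin{lemma}\label{lem-box}
Let $\delta>0$ and $K\geq1$. There exist $C_{\delta,K}$ and $k_0$ with the following property. Let $\Phi\in\mathcal D_N$, $\nr f\leq1$, $k_0\leq k\leq N/100$ and $X>0$. For $|n|\leq2N$, let $g_n$ have spectrum in $[n-2,n+2]$, with
\[
\nr{g_n}^2\leq m_n,\qquad\nr{g_n}_\infty^2\leq Km_n/X,\qquad\sum m_n\leq1.
\]
Then for every weight such that $\iint a\leq X$,
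\[
\iint(a*\varphi_k)|u|^2\lesssim C_{\delta,K}\iint a|u|^2+\delta+\big\Vert f-\textstyle\sum g_n\big\Vert.
\]
\end{lemma}

\begin{proof}
\step1 We construct a partition of unity. The \emph{mass} of a set is the sum of the $m_n$ over the integers it contains. Let $L$ be a large integer. Choose a nonempty set $Z\subset[-2N,2N]$ of at most $L+1$ points such that every interval disjoint from $Z$ has mass $\leq1/L$. Put $d(\xi)=\dist(\xi,Z)$. Let $\vartheta\in C_0^\infty(]-2,2[)$ be even, nonincreasing on $\R_+$ and equal to $1$ on $[-1,1]$. Set
\[
\Theta_j(\xi)=1-\prod_{z\in Z}\big(1-\vartheta(2^{-j}(\xi-z))\big),\qquad j_0\leq j\leq j_1,
\]
where $2^{j_0}\in[100k,200k[$ and $2^{j_1}\in[4N,8N[$. The function $\Theta_{j+1}-\Theta_j$ is nonnegative and supported in $\{2^j\leq d\leq2^{j+2}\}$. The masses $\mu_j$ of these sets have sum at most $3$.

Split $\{j_0,\dots,j_1-1\}$ into $O(L)$ blocks of consecutive integers, each of which is a singleton or satisfies $\sum\mu_j\leq1/L$. To a singleton $\{j\}$ we attach the $O(L)$ nonzero functions
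\[
(\Theta_{j+1}-\Theta_j)(\xi)\,\chi(2^{2-j}\xi-m),\qquad m\in\Z.
\]
Each is supported in an interval disjoint from $Z$. To any other block we attach the telescoping sum of the $\Theta_{j+1}-\Theta_j$. We add $1-\Theta_{j_1}$, call all these functions $\psi_1,\psi_2,\dots$, and put $\psi_0=\Theta_{j_0}$. Then:
\begin{enumerate}[(a)]
\item $\psi_i\geq0$, $\sum_{i\geq0}\psi_i=1$, and the $k$-neighborhoods of the supports have overlap bounded independently of $L$;
\item $\sum_n\psi_i(n)m_n\leq1/L$ for $i\geq1$;
\item there are at most $C_L$ functions, and each is a sum of at most $C_L$ terms equal to $1$ or to a multiplier as in lemma \ref{lem-jensen}, with $r\geq2^{j_0}$ and $\mathcal B$ depending only on $L$. In particular $|\psi_i'|\leq C_L/k$.
\end{enumerate}

\step2 Let $\phi$ be an even probability density which is the square of a real Schwartz function with spectrum in $[-1,1]$, and such that $\varphi\lesssim\phi$. By (a) and Plancherel's theorem,
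\begin{equation}\label{split}
\iint(a*\varphi_k)|u|^2\lesssim\sum_{i\geq0}\iint(a*\phi_k)|\psi_i(D)u|^2.
\end{equation}
The term $i=0$ is the average of $\iint a|e^{iyD}\psi_0(D)u|^2$ against $\phi_k(y)\,dy$. The values $|y|\geq M/k$ contribute at most $\delta$ if $M$ is large. For the other values lemma \ref{lem-jensen} applies uniformly, since $\psi_0$ only involves $r=2^{j_0}\asymp k$. Using this lemma also for the other $\psi_i$, we get
\begin{equation}\label{dark}
\iint(a*\phi_k)|\psi_0(D)u|^2+\sum_{i\geq1}\iint a|\psi_i(D)u|^2\leq C_{\delta,L}\iint a|u|^2+2\delta.
\end{equation}

\step3 It remains to estimate $\Sigma=\sum_{i\geq1}\iint b|\psi_i(D)u|^2$, where $b=a*\phi_k-a$. We have $|b|\leq1$ and $\iint b^2\leq4X$. Let $v_n=e^{-it\Phi(D)}g_n$. Replacing $\psi_i(D)u$ by $\sum_n\psi_i(n)v_n$ gives
\[
\Sigma=\sum_{n,n'}\kappa_{nn'}T_{nn'}+O\Big(\big\Vert f-\textstyle\sum g_n\big\Vert+C_L/k\Big),
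\]
where $T_{nn'}=\iint b\,v_n\overline{v_{n'}}$ and $\kappa_{nn'}=\sum_{i\geq1}\psi_i(n)\psi_i(n')\in[0,1]$.

If $|n-n'|\leq10$ then $\nr{\partial_x(v_n\overline{v_{n'}})}_{L^1_x}\lesssim\sqrt{m_nm_{n'}}$, so $|T_{nn'}|\lesssim\sqrt{m_nm_{n'}}/k$. These terms contribute $O(1/k)$.

For the other pairs, take a Schwartz function $\zeta(t)$ with compact spectrum and $\zeta\geq1$ on $[0,1]$. The space-time spectra of the $\zeta v_n\overline{v_{n'}}$ have bounded overlap. Indeed, for fixed $\eta=\xi-\xi'$ with $|\eta|\geq1$, the value of $\Phi(\xi)-\Phi(\xi-\eta)$ up to $O(1)$ determines $\xi$ up to $O(1)$. Moreover $\iint|\zeta v_nv_{n'}|^2\lesssim Km_nm_{n'}/X$ by \eqref{kernel}. Pairing with $b/\zeta$ and using (b), we obtain
\[
\Big|\sum_{|n-n'|>10}\kappa_{nn'}T_{nn'}\Big|^2\lesssim K\sum_{n,n'}\kappa_{nn'}m_nm_{n'}\leq\frac KL.
\]
We choose $L\geq K/\delta^2$, then $k_0$ large, and conclude with \eqref{split} and \eqref{dark}.
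\end{proof}

\begin{proof}[Proof of theorem \ref{th-model}]
Let $\nr f=1$, $k=N^{0.9}$ and $l=k^{0.81}$, so that $Nl/k^2\to0$ as $N\to\infty$. Take a real $\psi\in C_0^\infty(]-1,1[)$ with $\int\psi^2=1$, and put $\psi^\nu(x)=\psi(lx-\nu)$ for $\nu\in\R$. For any Fourier multiplier $m$,
\begin{equation}\label{comm}
\int\nr{[m(D),\psi^\nu]v}^2d\nu=\frac1{2\pi}\int|\hat\psi(\sigma)|^2\,\nr{(m(D+l\sigma)-m(D))v}^2d\sigma.
\end{equation}
For $t_0\in[0,1]$ let $Q=[t_0,t_0+k^{-2}]\times\{|lx-\nu|\leq2\}$ and $u^Q(t)=e^{-i(t-t_0)\Phi(D)}\psi^\nu u(t_0)$. By \eqref{comm},
\begin{equation}\label{local}
\int\nr{u^Q(t)-\psi^\nu u(t)}^2d\nu\lesssim(Nl/k^2)^2,\qquad|t-t_0|\leq k^{-2}.
\end{equation}

Let $G_n=\{|u_n|^2\leq K|u_n|^2*p_l\}$. At time $t_0$ define
\[
g_n=\tilde\chi(D/k-n)\big(\psi^\nu\one_{G_n}u_n\big),\qquad m_n=C_1l^{-1}(|u_n|^2*p_l)(\nu/l).
\]
For a large constant $C_1$ we have $\nr{g_n}^2\leq m_n$ and $\nr{g_n}_\infty^2\leq Klm_n/4$. Put $M_Q=\nr{\psi^\nu u(t_0)}^2+\sum m_n$ and $r_Q=\psi^\nu u(t_0)-\sum g_n$. Then $\int M_Q\,d\nu\lesssim1$, and
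\[
r_Q=\sum_n[\psi^\nu,\tilde\chi(D/k-n)]u_n+\sum_n\tilde\chi(D/k-n)\big(\psi^\nu\one_{G_n^c}u_n\big).
\]
The first sum is $O(N^{-\infty})$ in $L^2(d\nu\,dx)$ by \eqref{comm}. The second is almost orthogonal, and each $u_n$ is a $k$-wave up to \eqref{galileo}. So proposition \ref{prop-ui} gives
\[
\int_0^1\!\!\int\nr{r_Q}^2\,d\nu\,dt_0\lesssim\omega(K)+o(1).
\]

We rescale by $k$ and apply lemma \ref{lem-box} to $u^Q/\sqrt{M_Q}$ and $a\one_Q$. The parameters $(N,k,X)$ of the lemma are $(N^{1/10},N^{1/20},4k/l)$. This yields
\[
k^2\iint\big((a\one_Q)*\varphi_{N^{19/20}}\big)|u^Q|^2\lesssim C_{\delta,K}\,k^2\iint_Qa|u^Q|^2+\delta M_Q+M_Q^{1/2}\nr{r_Q}.
\]
Integrating in $(t_0,\nu)$ and using \eqref{local}, we find
\[
\iint(a*\varphi_{N^{19/20}})|u|^2\lesssim C_{\delta,K}\Big(\iint a|u|^2+o(1)\Big)+\delta+\omega(K)^{1/2}.
\]
It remains to choose $K$ and then $N_0$ large.
\end{proof}

\section{Application to quasimodes}\label{sec-quasi}

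From now on $h$ tends to $0$ along a sequence. We write $q^w$ for the semiclassical Weyl quantization, and refer to \cite{Zwo12} for the calculus, Egorov's theorem and the sharp G\aa rding inequality. The class $S_{1/4}$ is defined by $|\partial^\gamma q|\leq C_\gamma h^{-|\gamma|/4}$.

Let $n=n_h$ be real and bounded in $C_b^\infty(\R^2)$, with $|n-1|\leq\frac1{100}$, and let $P=-h^2\Delta-n$. Let $a:\R^2\to[0,1]$ be measurable. Throughout this section we assume that $u=u_h$ satisfies
\begin{equation}\label{qm}
\nr u=O(1),\qquad\nr{Pu}=O(h),\qquad\int a|u|^2\to0.
\end{equation}

\subsection{Regularization of the absorption}

\begin{proposition}\label{prop-reg}
Let $\frac12<\kappa<1$. Then $u$ is, up to $O(h)$, the sum of four functions $v$ with the following properties: $\nr v=O(1)$, $\nr{Pv}=O(h)$, the spectrum of $v$ lies in the disc of radius $2/h$, and
\[
\int(a*\psi)|v|^2\to0
\]
for a probability density $\psi$ on $\R^2$ which is supported in the disc of radius $h^{1/2}$ and satisfies $\nr{\partial^\gamma\psi}_{L^1}\leq C_\gamma h^{-\kappa|\gamma|}$.
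\end{proposition}

\begin{proof}
\step1 We first go slightly beyond the wave length. Given $M,\delta>0$, there is $C$ such that for all $\nu\in[\frac12,2]$, $0\leq b\leq1$ and $U\in H^2(B_{2M})$,
\[
\Big(\int_{B_M}b\Big)\int_{B_M}|U|^2\leq C\int_{B_M}b|U|^2+C\int_{B_{2M}}|(\Delta+\nu)U|^2+\delta\int_{B_{2M}}|U|^2.
\]
Otherwise, elliptic regularity and compactness would give a nonzero solution of $(\Delta+\nu)U=0$ and a weak limit $b\neq0$ with $bU=0$. This is impossible, since $U$ is analytic.

Let $\theta^r=r^{-2}\theta(\cdot/r)$, where $\theta$ is a smooth probability density supported in the unit disc. We apply the inequality to $u(z+h\cdot)$, $a(z+h\cdot)$ and $\nu=n(z)$, and integrate in $z$. This gives $\int(a*\theta^{Mh})|u|^2\to0$ for each fixed $M$, and hence also when $M\to\infty$ slowly enough, with $M\leq|\log h|$. Then $a_1=a*\theta^{Mh}$ satisfies $\nr{a_1u}\to0$ and $\nr{\nabla a_1}_\infty=o(1/h)$.

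\step2 By ellipticity, $u$ is up to $O(h)$ the sum of four functions $v=\chi_j(hD)u$, where $\chi_j(\zeta)$ is supported in $0.9\leq|\zeta|\leq1.1$, within $50^\circ$ of a coordinate half-axis. Since $\nr{[a_1,\chi_j(hD)]}\to0$, we have $\int a_1|v|^2\to0$. Call the coordinates $(t,x)$ and the dual variables $(\tau,\xi)$, so that $\tau>\frac12$ and $|\xi|\leq0.845$ on $\supp\chi_j$. As in \cite{KTZ07}, factorization of $\tau^2+\xi^2-n$ gives
\[
(hD_t+p^w(t,x,hD_x))v=O_{L^2(\R^2)}(h),
\]
where $p$ is real, has bounded derivatives, vanishes for $|\xi|\geq1$ and equals $-\sqrt{n-\xi^2}$ for $|\xi|\leq0.96$. In this last region $\partial_\xi^2p\asymp1$. If $U(t,t_0)$ is the unitary propagator on $L^2(\R)$, Duhamel's formula gives
\begin{equation}\label{duhamel}
\int\nr{v(t_0+s)-U(t_0+s,t_0)v(t_0)}^2dt_0=O(s^2).
\end{equation}

Fix $\kappa_0\in]\frac12,\kappa[$ and put $N=h^{-(2\kappa_0-1)/10}$. In steps 3 and 4 we prove the following claim.

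\emph{Assume $h^{-\kappa_0}\leq\Lambda\leq1/(20h)$, $0\leq b\leq1$, $\nr{\partial_xb}_\infty=o(\Lambda)$ and $\int b|v|^2\to0$. Let $b'$ be the convolution of $b$, in $x$, with $\varphi_{\Lambda N^{-1/20}}$. Then $\int b'|v|^2\to0$.}

\step3 We use the time and length scales
\[
L=\frac{N^2}{h\Lambda^2}\leq N^{-8},\qquad W=\frac{N^3}\Lambda=NLh\Lambda.
\]
Take a real $\sigma\in C_0^\infty(]-1,1[)$ with $\int\sigma^2=1$. For $z=(x_0,\xi_0)$ set
\[
A_z=(Wh\Lambda)^{-1/2}\,\sigma\Big(\frac{hD_x-\xi_0}{h\Lambda}\Big)\sigma\Big(\frac{x-x_0}W\Big).
\]
The operator $\int A_z^*BA_z\,dz$ is an average of conjugates of $B$ by translations of size $1/\Lambda$ and modulations of size $1/W$. Therefore
\[
\Big\Vert\int A_z^*BA_z\,dz-B\Big\Vert\lesssim\Lambda^{-1}\nr{[D_x,B]}+W^{-1}\nr{[x,B]}.
\]
Let $|t-t_0|\leq L$, $U=U(t,t_0)$ and $B=U^*b(t)U$. By Egorov's theorem, $UxU^*-x$ and $UhD_xU^*-hD_x$ are of the form $Lr^w+O(Lh)$, where $r$ has bounded derivatives and compact support in $\xi$. For such a symbol Schur's test gives $\nr{[r^w,b(t)]}\lesssim h\nr{\partial_xb}_\infty$. Thus $\nr{[D_x,B]}=o(\Lambda)$ and $\nr{[x,B]}=o(Lh\Lambda)$, so that
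\begin{equation}\label{decoh}
\int\jp{b(t)UA_zv(t_0),UA_zv(t_0)}\,dz=\jp{b(t)Uv(t_0),Uv(t_0)}+o(1)\nr{v(t_0)}^2.
\end{equation}
The same holds for $b'$. The region $|\xi_0|>0.9$ contributes $o(1)\nr{v(t_0)}^2$ to the integral, and we discard it.

\step4 Let $z(t)$ be the Hamiltonian trajectory of $p$ with $z(t_0)=z$. Let $T(t)$ be the phase space translation by $z(t)$, multiplied by the usual action phase. Then $T^*(hD_t+p^w)T=hD_t+q^w$, where $q$ is $p(t,z(t)+\cdot)$ minus its Taylor polynomial of order one. Put $q_0(\xi)=q(t_0,0,\xi)$ and
\[
w_z(t)=e^{-i(t-t_0)q_0(hD_x)/h}\,T(t_0)^*A_zv(t_0).
\]
For $|t-t_0|\leq L$, Taylor's formula gives $q-q_0=x^2r_1+x\xi r_2+L\xi^2r_3$, where the $r_i$ have bounded derivatives. Commuting $x$ with the Fourier multipliers, and using $Lh\Lambda+1/\Lambda\lesssim W$, we have
\[
\int\nr{x^i(hD_x)^jw_z(t)}^2dz\lesssim W^{2i}(h\Lambda)^{2j}\nr{v(t_0)}^2,\qquad i+j\leq2.
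\]
By Duhamel's formula, the norm of $U(t,t_0)A_zv(t_0)-T(t)w_z(t)$ in $L^2(dz\,dx)$ is then bounded by a constant times
\[
\frac Lh\big(W^2+Wh\Lambda+Lh^2\Lambda^2\big)\nr{v(t_0)}=L(LN^4+N^3+N^2)\nr{v(t_0)}=o(1)\nr{v(t_0)}.
\]

If we take $N/\Lambda$ as unit of length and $L$ as unit of time, $w_z$ is an $N$-wave. Here we extend the dispersion relation convexly beyond the spectrum of $w_z$; the constants $c_0,C_j$ are uniform because $h\Lambda\leq1$. Theorem \ref{th-model}, applied to $b$ translated along the trajectory, gives
\[
\int_{t_0}^{t_0+L}\jp{b'Tw_z,Tw_z}\,dt\leq C_\delta\int_{t_0}^{t_0+L}\jp{bTw_z,Tw_z}\,dt+\delta L\nr{A_zv(t_0)}^2.
\]
We integrate in $z$ and $t_0$, divide by $L$, and use \eqref{decoh} and \eqref{duhamel}. We get $\limsup\int b'|v|^2\lesssim\delta$ for every $\delta>0$, which is the claim.

\step5 Since $\nr{\partial_xb'}_\infty=o(\Lambda N^{-1/40})$, the claim can be iterated. We start from $b=a_1$ and $\Lambda=1/(20h)$. After a bounded number of steps we reach a function $b$ with $\nr{\partial_xb}_\infty\leq h^{-\kappa_0}$ and $\int b|v|^2\to0$. It is the convolution of $a$ with a probability density supported in a disc of radius $o(h^{1/2})$.

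A translation of $b$ by $O(h^\kappa)$ changes $\int b|v|^2$ by $o(1)$. In $x$ this is clear. In $t$ it follows from \eqref{duhamel} and the bound $\nr{[p^w,b(t)]}\lesssim h^{1-\kappa_0}$. A last convolution with $\theta^{h^\kappa}$ finishes the proof.
\end{proof}

\subsection{Absorption along short rays}
We write again $x$ for the variable in $\R^2$. Let $\bar x(t,w)$ be the projection of the Hamiltonian trajectory of $|\xi|^2-n(x)$ issued from $w\in\R^4$.

\begin{proposition}\label{prop-short}
Let $0<\alpha\leq\frac1{10}$, $\ell=h^\alpha$ and $\delta>0$. Let $q\in S_{1/4}$, with $0\leq q\leq1$, be supported in $|\xi|\leq2$. Assume that for every $w\in\supp q$ and almost every $|y|\leq h^{1/2}$,
\begin{equation}\label{short}
\frac1\ell\int_0^\ell a(\bar x(t,w)+y)\,dt\geq\delta.
\end{equation}
Then $\nr{q^wu}\to0$.
\end{proposition}

\begin{proof}
Let $v$ and $b=a*\psi$ be given by proposition \ref{prop-reg} with $\kappa=\frac12+\frac\alpha4$. Take $\chi_0\in C_0^\infty(\R^2,[0,1])$ equal to $1$ for $|\xi|\leq3$, and set
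\[
\bar b(w)=\frac1\ell\int_0^\ell b(\bar x(t,w))\,dt,\qquad G(w)=\chi_0(\xi)\int_0^\ell\Big(1-\frac t\ell\Big)b(\bar x(t,w))\,dt.
\]
Every derivative of $\bar x$ which involves $\xi$ is $O(t)$. So $\chi_0\bar b$ and $G/\ell$ belong to the class defined by
\[
|\partial_x^\gamma\partial_\xi^{\gamma'}r|\leq C_{\gamma\gamma'}\,h^{-\kappa|\gamma|-(\kappa-\alpha)|\gamma'|},
\]
as does $q$. After a dilation this is the standard calculus, with parameter $h^{1-2\kappa+\alpha}=h^{\alpha/2}$.

The derivative of $G$ along the flow is $\chi_0(\bar b-b)+O(\ell)$ in this class. In the Weyl expansion of $\frac ih[P,G^w]$ the only remainder comes from $n$, and it is $O(h^{2-3(\kappa-\alpha)})=o(1)$. Since $\nr{Pv}=O(h)$ and $\nr{G^w}=O(\ell)$, we obtain
\[
\jp{(\chi_0\bar b)^wv,v}=\int b|v|^2+\frac ih\jp{[P,G^w]v,v}+o(1)=o(1).
\]
By \eqref{short} we have $\chi_0\bar b\geq\delta q^2$. G\aa rding's inequality then gives $\nr{q^wv}\to0$.
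\end{proof}

\section{Uniform estimates on a closed surface}\label{sec-surface}

Let $M$ be a smooth closed connected surface and $0\leq a\in L^\infty(M)$. In the proofs we assume $a\leq1$, since \eqref{G} and \eqref{obs} below only change by constants when $a$ is multiplied by a positive number.

\subsection{Geodesics and tubes}
We identify $S^*M$ with the unit tangent bundle. For $w\in S^*M$ let $\nu$ be a unit normal field along $\gamma_w$, and put
\[
F_w(s,y)=\exp_{\gamma_w(s)}(y\nu(s)),\qquad I_\e(w)=\frac1{2\e}\int_0^T\!\!\int_{-\e}^\e a(F_w(s,y))\,dy\,ds.
\]

\begin{lemma}\label{lem-tube}
Let $X(w)=\int_0^Ta(\gamma_w(t))\,dt$. There is a constant $C$, depending on $T$ and uniform for metrics $C^2$-close to a given one, such that:
\begin{enumerate}[(i)]
\item if $X\geq c$ almost everywhere, then $\liminf_{\e\to0}\inf_wI_\e(w)\geq c/C$;
\item $\limsup_{\e\to0}I_\e(w)\leq CX(w)$ for almost every $w$.
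\end{enumerate}
\end{lemma}

\begin{proof}
Up to time $T$ the geodesic flow is bi-Lipschitz, and it preserves the Liouville measure. So the mean of $X$ on the ball $B(w,\e/C)$ is at most $CI_\e(w)+O(\e)$, and its mean on $B(w,C\e)$ is at least $I_\e(w)/C$, with suitable constants. The first fact gives (i). The second gives (ii) at the Lebesgue points of $X$.
\end{proof}

The condition of \cite{BG20} requires that the means of $a$ on the $\e$-neighborhoods of the geodesics of length $T$ stay bounded from below as $\e\to0$. By the lemma it is equivalent to \eqref{G}. We use the following two results of that paper.

\begin{proposition}[\cite{BG20}]\label{prop-BG}
\begin{enumerate}[(i)]
\item Equation \eqref{wave} is uniformly stabilized if and only if there are $C,h_0>0$ such that for $0<h\leq h_0$ and $u\in H^2(M)$,
\begin{equation}\label{obs}
\nr u\leq C\nr{a^{1/2}u}+\frac Ch\nr{(h^2\Delta_g+1)u}.
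\end{equation}
\item In that case \eqref{G} holds for some $T,c>0$.
\end{enumerate}
\end{proposition}

\subsection{Stable geometric control}

\begin{definition}
We say that $a$ \emph{stably controls} $(M,g)$ if there exist $T,c,\e_0>0$ and an integer $m\geq2$ such that \eqref{G} holds for the metric $e^{2f}g$ whenever $f\in C^\infty(M,\R)$ and $\nr f_{C^m}\leq\e_0$.
\end{definition}

\begin{remark}
For continuous $a$ this is equivalent to the usual geometric control condition, by compactness. In general it does not force $a$ to be bounded from below on any open set. An example is the characteristic function of the complement of a dense union of discs whose radii have a small sum.
\end{remark}

\begin{theorem}\label{th-stable}
If $a$ stably controls $(M,g)$, then \eqref{obs} holds, with the same constants, for all metrics $e^{2f}g$ with $f$ in a neighborhood of $0$ in $C^\infty(M)$. In particular \eqref{wave} is uniformly stabilized.
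\end{theorem}

We argue by contradiction. We then have a sequence $h\to0$, metrics $g_h=e^{2f_h}g$ with $f_h\to0$ in $C^\infty$, and functions $u$ such that
\begin{equation}\label{contra}
\nr u=1,\qquad\nr{(h^2\Delta_{g_h}+1)u}=o(h),\qquad\int a|u|^2\to0.
\end{equation}
Geodesics and Fermi maps now refer to $g_h$. Let $\delta>0$ and $\ell=h^\alpha$, with $0<\alpha\leq\frac1{10}$. We call $w\in S^*M$ \emph{$\ell$-transparent} if there is $y\in C^\infty([0,\ell])$ such that $\nr y_{C^{m+2}}\leq h^{1/5}$ and
\begin{equation}\label{transp}
\limsup_{\e\to0}\frac1{2\e}\int_0^\ell\!\!\int_{-\e}^\e a\big(F_w(s,y(s)+r)\big)\,dr\,ds\leq\delta\ell.
\end{equation}

\begin{proposition}\label{prop-chain}
Assume \eqref{contra}, and fix $\delta$ and finitely many exponents $\alpha$. For small $h$ there is a geodesic $\gamma$ such that $\dot\gamma(s)$ is $h^\alpha$-transparent, for all these $\alpha$ and all $s\in[0,2T]$ outside a set of measure at most $\delta$.
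\end{proposition}

\begin{proof}
\step1 Fix $\alpha$, and let $\mathcal O$ be the set of points of $S^*M$ which are not $\ell$-transparent. Choose $q_\alpha\in S_{1/4}(T^*M)$ with values in $[0,1]$, equal to $1$ within distance $h^{1/4}$ of $\mathcal O$ and supported within distance $Ch^{1/4}$. We show that $\Op_h(q_\alpha)u\to0$.

Cover $M$ by small isothermal charts for $g$, in which $g_h=n_h|dx|^2$ with $|n_h-1|\leq\frac1{100}$. After multiplication by a cutoff and extension of $n_h$, the function $u$ satisfies \eqref{qm}. Let $w'\in\supp q_\alpha$ lie above a small neighborhood of the support of the cutoff, and take $w\in\mathcal O$ at distance $O(h^{1/4})$ from $w'$. At zero energy, the trajectories of $|\xi|^2-n_h$ are geodesics travelled at a speed close to $2$. Hence for $|y|\leq h^{1/2}$ the curve $t\mapsto\bar x(t,w')+y$ is a graph over $\gamma_w$ with $C^{m+2}$ norm $O(h^{1/4})$. The part $0\leq t\leq\ell$ covers the parameters $Ch^{1/4}\leq s\leq\ell$.

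Let $y$ be a Lebesgue point of $J(y)=\int_0^\ell a(\bar x(t,w')+y)\,dt$. Averaging $J$ on discs of radius $C\e$, we see that the left side of \eqref{transp} for this graph is at most $CJ(y)+Ch^{1/4}$. Since $w\in\mathcal O$, it follows that $J(y)\geq\delta\ell/C$. So proposition \ref{prop-short} applies in each chart.

\step2 Let $\phi^t$ be the Hamiltonian flow of $\frac12|\xi|_{g_h}^2$, and let $Q=\sum_\alpha\int_0^{2T}q_\alpha\circ\phi^t\,dt$. By \eqref{contra}, $u$ is invariant up to $o(1)$ and a phase under the corresponding propagator, for bounded times. Egorov's theorem in $S_{1/4}$ then gives $\jp{\Op_h(Q)u,u}\to0$.

If the conclusion failed along a subsequence, we would have $Q\geq\delta$ within distance $h^{1/4}/C$ of $S^*M$. By ellipticity, $u$ is microlocalized in this region up to $o(1)$. G\aa rding's inequality would give $\liminf\re\jp{\Op_h(Q)u,u}\geq\delta$, a contradiction.
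\end{proof}

\begin{proof}[Proof of theorem \ref{th-stable}]
We join the transparent arcs into a geodesic of a nearby metric. Some care is needed, because $\gamma$ may almost retrace itself.

\step1 Let $r_0<T$ be small compared with the injectivity radius, and let $\delta\ll r_0$. Fix an integer $K\geq2T/\delta$, let $A=4m+8$, and define $\sigma_0,\dots,\sigma_K$ by
\[
\sigma_K=h^{1/5},\qquad\sigma_{i+1}=\sigma_i^A.
\]
Let $\gamma$ be given by proposition \ref{prop-chain} for the lengths $\sigma_i^2$, $0\leq i<K$. Let $P_i$ be the first time $s\in[r_0,2T]$ at which $\dist(\dot\gamma(s),\dot\gamma(0))\leq\sigma_i$, and $P_i=2T$ if there is none. The sequence $(P_i)$ is nondecreasing, so $P_{i+1}-P_i\leq\delta$ for some $i<K$. We put $P=P_{i+1}$ and $\ell=\sigma_i^2$.

\step2 Consider times such that
\begin{equation}\label{pairs}
s\in[2\delta,P-2\delta],\qquad s'\in[-\delta/2,P+\delta/2],\qquad|s-s'|\geq r_0.
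\end{equation}
Then $|s-s'|<P_i$. As the flow is bi-Lipschitz, $\dist(\dot\gamma(s),\dot\gamma(s'))\gtrsim\sigma_i$. Also $\dist(\dot\gamma(s),-\dot\gamma(s'))\gtrsim1$, since the flow at time $(s'-s)/2$ maps these two vectors to opposite unit vectors.

Call $s$ \emph{free} if $\dist(\gamma(s),\gamma(s'))\geq10\ell$ for all $s'$ as in \eqref{pairs}. The times $s\in[2\delta,P-2\delta]$ which are not free have measure $O(\sigma_i)$. To see this, cut $\gamma$ into a bounded number of short arcs. Suppose that two of them come within $10\ell$ of each other at times satisfying \eqref{pairs}. The signed distance $d(s)$ from the first arc to the prolongation of the second satisfies $|d''|\lesssim|d|+|d'|$, and at one point $|d'|\gtrsim\sigma_i\gg|d|$. As the arcs are short, $|d'|\gtrsim\sigma_i$ along the whole first arc. So $|d|\leq10\ell$ only for a time $O(\ell/\sigma_i)$.

By averaging over $s_0$, we find a progression $s_0+\ell\Z$ with the following property. The intervals $J_\nu=[s_\nu,s_\nu+\ell]$, where $s_\nu$ runs over the free and $\ell$-transparent times of the progression, cover $[0,P]$ up to a set of measure $O(\delta)$. The rectangles
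\[
R_\nu=F(J_\nu\times[-\ell,\ell]),\qquad F=F_{\dot\gamma(0)},
\]
are embedded and have disjoint interiors.

\step3 Let $y_\nu$ be the graph over $J_\nu$ given by transparency. Let $\chi_\nu$ be a cutoff at scale $\delta\ell$, supported inside $J_\nu$ and equal to $1$ on a fraction $1-\delta$ of it. Put $y=\sum\chi_\nu y_\nu$.

If $P<2T$ we modify $y$ so that the curve closes up. In that case the geodesic $s\mapsto\gamma(s-P)$ is, in the coordinates $F$, the graph of a function $y^*$ with $\nr{y^*}_{C^{m+2}}\lesssim\sigma_{i+1}$. On the last interval $J_\nu$ we let $y$ pass smoothly from $0$ to $y^*$, and we take $y=y^*$ afterwards.

Let $\tilde\gamma(s)=F(s,y(s))$. If $P=2T$, this is a curve of length $2T+o(1)$. If $P<2T$, it closes up smoothly at $\gamma(0)$ after a length $P+o(1)$. In both cases it is a geodesic outside the $J_\nu$, it meets $R_\nu$ only along the arc over $J_\nu$, and
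\[
\nr y_{C^0}\lesssim\sigma_{i+1},\qquad\nr y_{C^{m+2}}\leq C_\delta\,\sigma_{i+1}\ell^{-m-2}.
\]

\step4 A curve is a geodesic of $e^{2f}g_h$, up to parametrization, exactly when the normal derivative of $f$ equals its geodesic curvature for $g_h$. This is achieved by a function which vanishes outside the $R_\nu$ and is given on each of them by
\[
f(F(s,r))=\mu(s)\,(r-y(s))\,\vartheta(2r/\ell).
\]
Here $\vartheta$ is the cutoff of lemma \ref{lem-box}, and $\mu$ is the geodesic curvature times a smooth function of $(s,y,y')$. We have
\[
\nr f_{C^m}\leq C_\delta\,\sigma_{i+1}\ell^{-2m-2}=C_\delta\,\sigma_i^4\to0.
\]
So for small $h$ the metric $e^{2(f+f_h)}g$ satisfies \eqref{G}.

A segment of length $T$ of its geodesic $\tilde\gamma$ covers the curve at most $1+2T/r_0$ times. By \eqref{transp} and $a\leq1$, this segment has $\limsup_{\e\to0}I_\e\leq C\delta$, with $C$ independent of $\delta$. For small $\delta$ this contradicts lemma \ref{lem-tube}(i).
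\end{proof}

\subsection{Generic metrics}

\begin{theorem}\label{th-generic}
Let $M$ be a closed connected surface and $0\leq a\in L^\infty(M)$. There is a meagre subset $\mathcal N_a$ of the space of smooth metrics, with the $C^\infty$ topology, such that for $g\notin\mathcal N_a$ the following are equivalent:
\begin{enumerate}[(i)]
\item condition \eqref{G} holds for some $T,c>0$;
\item the estimate \eqref{obs} holds;
\item equation \eqref{wave} is uniformly stabilized.
\end{enumerate}
The same statement is true within each conformal class.
\end{theorem}

\begin{proof}
Let $\mathcal F_j$ be the set of metrics which satisfy \eqref{G} with $T=j$ and $c=1/j$. Identify the cosphere bundles of the various metrics by radial projection. The function $X$ of lemma \ref{lem-tube} depends continuously on $g$ with values in $L^1$. This is clear for continuous $a$, and it extends to all $a$ by density in $L^1$ and invariance of the Liouville measure. Hence $\mathcal F_j$ is closed, and $\mathcal N_a=\bigcup_j\partial\mathcal F_j$ is meagre.

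If $g\notin\mathcal N_a$ satisfies (i), it lies in the interior of some $\mathcal F_j$. Then $a$ stably controls $(M,g)$, and theorem \ref{th-stable} gives (ii). The other implications are proposition \ref{prop-BG}. The argument is the same in a conformal class.
\end{proof}

\section{A necessary and sufficient condition for the dissipative Helmholtz equation}\label{sec-helm}

Let $E,\varrho>0$. Let $\mathcal V$ be the set of real $V_1\in C^\infty(\R^2)$ such that $\sup V_1<E$ and all the seminorms $\sup\jp x^{\varrho+|\gamma|}|\partial^\gamma V_1|$ are finite. It is an open subset of a Fr\'echet space. Let $V_2\in L^\infty(\R^2)$ be nonnegative with compact support, and let $\bar x(t,w)$ now denote the trajectories of $p=|\xi|^2+V_1$. We consider the following condition: for each $R$ there exist $T,c>0$ such that
\begin{equation}\label{H}
\int_0^T\big(V_2+\one_{|x|>R}\big)(\bar x(t,w))\,dt\geq c\quad\text{for almost every }w\in p^{-1}(E).
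\end{equation}
For continuous $V_2$ it says that each bounded trajectory of energy $E$ meets $\{V_2>0\}$, which is the condition of \cite{Roy10}.

\begin{theorem}\label{th-helm}
Given $E$ and $V_2$, there is a meagre set $\mathcal N\subset\mathcal V$ with the following property. Let $V_1\in\mathcal V\setminus\mathcal N$ and $s>\frac12$. Then condition \eqref{H} holds if and only if there are $C,h_0>0$ and a neighborhood $I$ of $E$ such that
\begin{equation}\label{res}
\nr{\jp x^{-s}(H_h-z)^{-1}\jp x^{-s}}\leq\frac Ch,\qquad0<h\leq h_0,\quad\re z\in I,\quad\im z>0.
\end{equation}
The condition is necessary for every $V_1\in\mathcal V$.
\end{theorem}

\begin{proof}
\step1 As in the proof of theorem \ref{th-generic}, the set of potentials satisfying \eqref{H} with given integers $R$, $T$ and $1/c$ is closed. Let $\mathcal N$ be the union of the boundaries of these sets.

Fix a large integer $R$, with $\supp V_2\subset B_R$. View $B_{3R}$ as a subset of a large flat torus $M$, and let $n>0$ be smooth on $M$ and equal to $E-V_1$ on $B_{3R}$. Put
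\[
g=n|dx|^2,\qquad a=V_2+\one_{M\setminus B_R}.
\]
In $B_{2R}$, the geodesics of $e^{2f}g$ are, up to parametrization, the trajectories of energy $E$ for the potential $E-e^{2\chi_0f}(E-V_1)$, where $\chi_0\in C_0^\infty(B_{3R})$ equals $1$ on $B_{2R}$. A curve which does not stay in $B_{2R}$ spends a definite time outside $B_R$. Hence \eqref{H}, for this $R$, is equivalent to \eqref{G} for $(g,a)$. Moreover, if it holds and $V_1\notin\mathcal N$, then $a$ stably controls $(M,g)$.

We also fix $\chi_1\in C_0^\infty(B_{2R})$ equal to $1$ on $B_{R+1}$.

\step2 Assume \eqref{res}, and let $u\in H^2(M)$. Letting $z\to E$ gives
\[
\nr{\chi_1u}\leq Ch^{-1}\nr{(H_h-E)\chi_1u}.
\]
The commutator $[h^2\Delta,\chi_1]$ is supported in the interior of $M\setminus B_R$, where $a=1$. So interior elliptic estimates give \eqref{obs}. By proposition \ref{prop-BG}, \eqref{H} holds for all large $R$, and hence for all $R$.

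\step3 Conversely, assume \eqref{H} and $V_1\notin\mathcal N$. We may suppose $2s<\min(2,1+\varrho)$. We argue by contradiction, as in \cite{Bur02}. If \eqref{res} fails, there are $h\to0$, $z$ with $\im z>0$ and $E_h=\re z\to E$, and $u\in H^2(\R^2)$ such that
\[
\nr{\jp x^{-s}u}=1,\qquad\nr{\jp x^s(H_h-z)u}=o(h).
\]
The imaginary part of $\jp{(H_h-z)u,u}$ gives
\[
h\int V_2|u|^2+\im z\,\nr u^2=o(h).
\]
In particular $\im z=o(h)$, and $\nr{\jp x^s(H^1-z)u}=o(h)$, where $H^1=-h^2\Delta+V_1$. The equation also gives $\nr{h\nabla u}\lesssim\nr u$ and $\nr{\jp x^{-s}h\nabla u}\lesssim1$.

Let $\eta(r)$ be smooth and nondecreasing, equal to $0$ for $r\leq R-2$ and to $1$ for $r\geq R-1$. Let $\psi$ be radial with $\partial_r\psi=\eta(r)(1-r^{1-2s})$, and put $\mu=(2s-1)\eta(r)r^{-2s}$. If $R$ is large enough, then
\[
\nabla^2\psi\geq\mu,\qquad|\nabla\psi\cdot\nabla V_1|\leq E\mu/2,\qquad|V_1|\mu\leq E\mu/4.
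\]
For $A=\frac12(\nabla\psi\cdot hD+hD\cdot\nabla\psi)$ we have
\[
\frac ih[H^1,A]=2\,hD\cdot\nabla^2\psi\,hD-\nabla\psi\cdot\nabla V_1-\frac{h^2}2\Delta^2\psi.
\]
Since $\nabla\psi$ is bounded, the estimates above show that the expectation of this operator in the state $u$ is $o(1)$. Multiplying the equation by $\mu\bar u$, we also get
\[
\int\mu|h\nabla u|^2=\int\mu(E_h-V_1)|u|^2+o(1).
\]
It follows that $\int\mu(|u|^2+|h\nabla u|^2)\to0$.

Therefore $v=\chi_1u$, seen as a function on $M$, satisfies
\[
\liminf\nr v\geq1,\qquad\int a|v|^2\to0,\qquad\nr{(h^2\Delta+n+E_h-E)v}=o(h).
\]
The metrics $(n+E_h-E)|dx|^2$ are conformal to $g$ and converge to it in $C^\infty$. This contradicts theorem \ref{th-stable}.
\end{proof}

\end{document}
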